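\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\yv}{y_{\mathcal V}}
\newcommand{\yh}{y_{\mathcal H}}

\begin{document}
\title[Symmetric spaces, Hopf fibrations and Einstein Finsler metrics]{Symmetric spaces, Hopf fibrations and non-Randers Einstein Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct homogeneous Einstein Finsler metrics which are not of Randers type, and reversible non-Riemannian Einstein Finsler metrics with positive Einstein constant on closed manifolds. All of them are smooth and strongly convex on the whole slit tangent bundle and have vanishing S-curvature. Firstly, every simply connected symmetric space of compact type and rank at least two carries Einstein metrics depending on an arbitrary function. On compact simple Lie groups they can be chosen left invariant, and on $SU(r)$ with $r\geq3$, $Spin(4r+2)$ and $E_6$ also reversible. Secondly, on the product of an odd dimensional sphere and a symmetric space we classify the invariant Einstein metrics. They form an open subset of a function space. Thirdly, for large $q$, each of $S^{4q+3}$ and $\mathbb{C}P^{2q+1}$ carries at least $q/(\log q)^5$ reversible homogeneous Einstein metrics which are non-Riemannian and pairwise non-homothetic.
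\end{abstract}

\maketitle

\section{Introduction}

A Finsler metric $F$ is called {\it Einstein}, with Einstein constant $\lambda$, if $\Ric=\lambda F^2$. S.S. Chern asked whether every manifold carries such a metric (see \cite{BR,CS}). In this paper a Finsler metric is always smooth and strongly convex on the whole slit tangent bundle. With this convention, closed examples with $\lambda\neq0$ are scarce. Zermelo navigation with a Killing field turns a Riemannian Einstein metric into an Einstein metric of Randers type \cite{BR,BRS}, and this accounts for the homogeneous examples in \cite{De}. R. Bryant found non-Randers metrics of constant flag curvature on spheres \cite{Br}. None of these non-Riemannian examples is {\it reversible}, i.e., satisfies $F(-y)=F(y)$.

Symmetric spaces seem to be a poor place to look for more. M. Xu and J. Tan \cite{XT} proved that, for a compact semi simple $G$, all $G$-invariant Finsler metrics on $G/H$ are Berwald exactly when $G/H$ is locally a product of symmetric spaces and copies of $Spin(7)/G_2$ and $G_2/SU(3)$. A symmetric space of higher rank has an infinite dimensional supply of invariant metrics. But the Ricci curvature of a Berwald metric is quadratic, so those which are Einstein with $\lambda\neq0$ are Riemannian. This leads to the following question.
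\medskip

\noindent{\bf Question}\quad{\it Let $\lambda\neq0$. Must a homogeneous Einstein Finsler metric be of Randers type? Must a reversible Einstein Finsler metric on a closed manifold be Riemannian?}
\medskip

We show that both answers are negative, by two independent constructions. The first one uses the invariant functions which define the Berwald metrics above, but as the strength of a wind rather than as a norm.

We say that a set of Finsler metrics on an $n$-manifold has {\it infinitely many moduli} if, for every $p$, it contains a smooth family parametrized by an open subset of $\mathbb{R}^p$, in which each isometry class has Hausdorff dimension at most $n^2+n$.
\medskip

\noindent{\bf Theorem A}\quad{\it Let $(M,g)$ be a closed connected Riemannian manifold with $\Ric=\lambda g$, $\lambda>0$. Suppose that it has a nonzero Killing field, and that its holonomy group is not transitive on the unit sphere. Then the non-Randers Finsler metrics on $M$ with $\Ric=\lambda F^2$ and vanishing S-curvature have infinitely many moduli. If some tangent vector $v$ does not have $-v$ in its holonomy orbit, the same is true for the reversible ones. In particular:
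\begin{enumerate}
\item the first statement applies to every simply connected symmetric space of compact type and rank at least $2$;
\item the second applies when the restricted root system has a component of type $A_r$ or $D_{2r+1}$ with $r\geq2$, or of type $E_6$;
\item on a compact simple Lie group of rank at least $2$, the metrics in (1) and (2) can be chosen left invariant.
\end{enumerate}}
\medskip

For instance, Theorem A applies to $S^2\times S^2$, and gives reversible metrics on $SU(3)/SO(3)$ and reversible left invariant metrics on $SU(3)$. In Riemannian geometry the situation is the opposite. Einstein metrics on a closed manifold have locally finite dimensional moduli, and by N. Koiso's work most symmetric spaces of compact type are rigid (see Chapter 12 of \cite{Be}).

The metrics in Theorem A are explicit. They are defined by
$$F(v+f(v)\xi)=|v|,$$
where $\xi$ is a Killing field and $f$ is any small positively $1$-homogeneous function which is invariant under parallel transport. For $f=c|v|$ this is the usual Zermelo navigation, whose geodesics and Jacobi fields were described by A. Katok \cite{Ka} and by P. Foulon and V. Matveev \cite{FM}. For a general $f$ the Jacobi equation acquires a new term. This term is nilpotent, so the Ricci curvature does not see it.

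The next theorem shows that on some homogeneous manifolds this construction gives all invariant Einstein metrics. Let $S^{2k+1}$, $k\geq1$, be the unit sphere with the unit Hopf field $\xi$. Let $N=K/H$ be a symmetric space of compact type with connected $K$, endowed with the invariant metric $g_N$ satisfying $\Ric=2k\,g_N$. Denote by $\mathbb{B}$ the closed unit ball of $T_oN$.
\medskip

\noindent{\bf Theorem B}\quad{\it A $U(k+1)\times K$-invariant Finsler metric on $S^{2k+1}\times N$ is Einstein if and only if, after a rescaling, its indicatrix at the origin is
\begin{equation}\label{eqB}
\{(y_1,y_2)\ :\ |y_1-w(y_2)\xi|^2+|y_2|^2=1\}
\end{equation}
for a smooth $H$-invariant function $w$ on $\mathbb{B}$. So the invariant Einstein metrics with $\lambda=2k$ are parametrized by an open neighborhood of $0$ in $C^\infty(\mathbb{B})^H$.}
\medskip

The first construction gives nothing new on spaces of rank one. There we have a different phenomenon. By W. Ziller's classification \cite{Zi}, each of $S^{4q+3}$ and $\mathbb{C}P^{2q+1}$ has exactly two $Sp(q+1)$-invariant Riemannian Einstein metrics up to scaling. On the sphere, the second one is G. Jensen's metric \cite{Je}.
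\medskip

\noindent{\bf Theorem C}\quad{\it For all sufficiently large $q$, each of $S^{4q+3}$ and $\mathbb{C}P^{2q+1}$ carries at least $q/(\log q)^5$ pairwise non-homothetic $Sp(q+1)$-invariant Einstein Finsler metrics which are reversible and non-Riemannian. They have positive Einstein constants and vanishing S-curvature. Apart from the invariance, the same holds on every $3$-Sasakian manifold of dimension $4q+3$, and on the twistor space of every positive quaternionic K\"ahler manifold of dimension $4q$.}
\medskip

The closest earlier work is that of L. Huang and X. Mo \cite{HM}. They reduced the Einstein condition for a class of homogeneous metrics on $S^{4q+3}$ to a second order ODE, and obtained infinitely many solutions. Related reductions and families of solutions appear in \cite{CS,Hu,HS}. We use a reduction of this kind as well. The ODE is singular at certain tangent directions, and its general solution is not smooth there (see Remark \ref{rem-circle} and Lemma \ref{lem-ends}). We know of no earlier proof that a non-Randers solution is smooth and strongly convex in all directions. That is the content of Theorem C.

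The strategy for Theorem C is to shoot from the second Riemannian Einstein metric. Nearby solutions oscillate many times around it, and we find a smooth solution each time an oscillation disappears. This idea is familiar from C. B\"ohm's work on cohomogeneity one Einstein metrics \cite{Bo}. The new difficulty is that rapid oscillation destroys convexity. We overcome it by working near the turning point of the linearized equation, where a tiny amplitude becomes large within a single half period.

All our manifolds also carry Riemannian Einstein metrics, so we do not answer Chern's question. Its homogeneous version suggests

\begin{problem}
Is there a compact homogeneous manifold which has an invariant Einstein Finsler metric, but no invariant Riemannian Einstein metric?
\end{problem}

Section 2 collects the curvature formulas that we need. Theorems A, B and C are proved in Sections 3, 4 and 5 respectively.

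\section{Preliminaries}

\subsection{Jacobi equation and Ricci curvature}
The geodesics of a Finsler metric solve $\ddot x^i+2\mathrm{G}^i(x,\dot x)=0$. The Ricci curvature, and the S-curvature for a volume form $\sigma\,dx$, are (see \cite{Sh})
\begin{equation}\label{eqRic}
\Ric=2\mathrm{G}^i_{x^i}-y^j\mathrm{G}^i_{x^jy^i}+2\mathrm{G}^j\mathrm{G}^i_{y^jy^i}-\mathrm{G}^i_{y^j}\mathrm{G}^j_{y^i},\qquad
S=\mathrm{G}^i_{y^i}-y^i(\log\sigma)_{x^i}.
\end{equation}

\begin{lemma}\label{lem-trace}
Suppose that, in some frame along a geodesic $\gamma$, the Jacobi fields are the solutions of $J''+P_1J'+P_0J=0$. Then
$$\Ric(\gamma')=\tr P_0-\tfrac12(\tr P_1)'-\tfrac14\tr P_1^2 .$$
If the frame has constant volume, then $S(\gamma')=\tfrac12\tr P_1$.
\end{lemma}

\begin{proof}
Use coordinates with $\sigma=1$. In the coordinate frame, $P_1=2\mathrm{G}_y$ and $P_0=2\mathrm{G}_x$, so the formulas are (\ref{eqRic}). A change of frame $J=B\tilde J$ gives $\tilde P_1=B^{-1}(P_1B+2B')$ and $\tilde P_0=B^{-1}(B''+P_1B'+P_0B)$. Hence it conjugates $P_0-\frac12P_1'-\frac14P_1^2$ by $B$, and it adds $2(\log|\det B|)'$ to $\tr P_1$.
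\end{proof}

Let $\nabla$ be the Levi-Civita connection of a Riemannian metric $g$. For a fiber preserving map $W:TM\backslash0\to TM$, we denote by $\partial W$ its derivative along the fibers, and by $\nabla W$ its covariant derivative with the argument $y$ moved in parallel.

\begin{lemma}\label{lem-spray}
If the geodesics of $F$ solve $\nabla_{\gamma'}\gamma'+2W(\gamma')=0$, and $\tr\partial W=0$, then
$$\Ric_F=\Ric_g+2\tr\nabla W-\tr(\partial W)^2,$$
and $S=0$ for the volume form of $g$.
\end{lemma}

\begin{proof}
The Jacobi equation is $J''+R(J,\gamma')\gamma'+2\nabla_JW+2\partial W(J')=0$. Apply Lemma \ref{lem-trace} in a $\nabla$-parallel frame.
\end{proof}

\subsection{Parallel functions}
A {\it parallel function} on a connected Riemannian manifold $M$ is a smooth positively $1$-homogeneous function $f$ on $TM\backslash0$ which is invariant under parallel transport. Such functions correspond to the holonomy invariant smooth functions on one unit sphere. The parallel functions which are norms are the Berwald metrics studied by Z. Szab\'o \cite{Sz}.

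Let $\nu=\nu(v)$ be the gradient of $f$ along the fibers. For any vector field $v(t)$ along a curve, we have $\frac{d}{dt}f(v)=\langle\nu(v),v'\rangle$. If $v(t)$ is parallel, so is $\nu(v(t))$. The next lemma also follows from a theorem of B. Kostant \cite{Ko}.

\begin{lemma}\label{lem-Kostant}
Let $M$ be closed, $f$ a parallel function and $\xi$ a Killing field. Then $\langle\nu(v),\nabla_v\xi\rangle=0$, and the flow of $\xi$ preserves $f$.
\end{lemma}

\begin{proof}
The function $f$ is annihilated by all horizontal vector fields on $TM\backslash0$, hence by their brackets. So $\langle\nu(v),R(\cdot,\cdot)v\rangle=0$. Along a geodesic $c$, the field $\nu(c')$ is parallel and $\xi$ is a Jacobi field. So $\langle\nu(c'),\xi\rangle$ has vanishing second derivative. Being bounded, it is constant, which gives $\langle\nu(v),\nabla_v\xi\rangle=0$. This expression is the derivative of $f$ along the lifted flow of $\xi$.
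\end{proof}

\subsection{Foliations of Hopf type}\label{sec-Hopf}
Let $(M_1,g)$ be an Einstein manifold with a Riemannian foliation whose leaves are totally geodesic, of dimension $d$ and codimension $m$. We write the Einstein constant as $\alpha+m$. Let $A$ be the O'Neill tensor. We call the foliation {\it of Hopf type} if $|A_XV|=|X||V|$ for all horizontal $X$ and vertical $V$. We need three standard examples (see \cite{Be,BG}):
\begin{enumerate}
\item the Hopf circles on $S^{2k+1}$, with $(d,m,\alpha)=(1,2k,0)$;
\item the canonical foliation of a $3$-Sasakian manifold, for example $S^{4q+3}$, with $(d,m,\alpha)=(3,4q,2)$;
\item the twistor fibration of a positive quaternionic K\"ahler manifold, for example $\mathbb{C}P^{2q+1}\to\mathbb{H}P^q$, with the K\"ahler--Einstein metric scaled so that $(d,m,\alpha)=(2,4q,4)$.
\end{enumerate}

For a tangent vector $y=\yv+\yh$, split into vertical and horizontal parts, put
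$$a=|\yv|^2,\qquad b=|\yh|^2,\qquad Q(y)=A_{\yh}\yv .$$
The vector $Q$ is horizontal and orthogonal to $\yh$. Since $A_X$ is skew symmetric, and $A_XY=-A_YX$ for horizontal $X,Y$, we have
\begin{equation}\label{eqQ}
\langle A_Q\yv,\yh\rangle=-|Q|^2=-ab .
\end{equation}
The derivatives of $a$ and $b$ in the direction $X$, with $y$ moved in parallel, are
\begin{equation}\label{eqda}
\nabla_Xa=-\nabla_Xb=2\langle A_{X_{\mathcal H}}\yv,\yh\rangle .
\end{equation}
The canonical variation of $g$ is $g_t(y,y)=ta+b$, $t>0$. By Section 9.G of \cite{Be}, in particular Proposition 9.70, its geodesic equation and Ricci curvature are
\begin{gather}
\nabla_{\gamma'}\gamma'+2(t-1)Q(\gamma')=0,\label{eqgt}\\
\Ric_{g_t}(y)=(\alpha+mt^2)a+(\alpha+m+2d-2dt)b.\label{eqRict}
\end{gather}

\section{Navigation with a parallel function}

\subsection{Geodesics and Ricci curvature}
Let $(M,g)$ be a closed connected Riemannian manifold, $\xi$ a Killing field with flow $\psi_t$, and $f$ a parallel function. Put
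$$\Phi(v)=v+f(v)\xi .$$
Suppose that $f$ is sufficiently $C^2$-small on the unit sphere. Then $\Phi$ is a diffeomorphism of $TM\backslash0$, its fiberwise Jacobian $1+\langle\nu,\xi\rangle$ is positive, and $F_f(\Phi(v))=|v|$ defines a Finsler metric $F_f$. This metric is reversible if $f$ is odd.

\begin{theorem}\label{thm-nav}
The geodesic of $F_f$ with initial vector $\Phi(v)$ is $\gamma(t)=\psi_{tf(v)}(\exp(tv))$. Moreover,
$$\Ric_{F_f}(\Phi(v))=\Ric_g(v,v),$$
and $S=0$ for the volume form of $g$.
\end{theorem}

\begin{proof}
Firstly we find the geodesics. Use $\Phi$ to identify the indicatrix bundle of $F=F_f$ with the unit sphere bundle $\pi:SM\to M$ of $g$. Differentiating $F(\Phi(v))=|v|$ along the fiber at a unit vector $v$, we get
$$dF_{\Phi(v)}=\langle v-z\nu,\cdot\rangle,\qquad z=\frac{\langle v,\xi\rangle}{1+\langle\nu,\xi\rangle}=dF_{\Phi(v)}(\xi).$$
So the Hilbert form of $F$ is $\omega=\theta-z\beta$, where $\theta=\langle v,d\pi\,\cdot\rangle$ and $\beta=\langle\nu,d\pi\,\cdot\rangle$.

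Let $X$ be the geodesic field of $g$ on $SM$, and $\hat\xi$ the lift of $\xi$. We have $\mathcal{L}_X\theta=0$. Since $\frac{d}{dt}\langle\nu,J\rangle=\langle\nu,J'\rangle$ for each Jacobi field $J$, we have $\mathcal{L}_X\beta=df$. The Killing equation and Lemma \ref{lem-Kostant} give $Xz=0$. Hence $\mathcal{L}_X\omega=-z\,df$. The flow of $\xi$ preserves $g$, $\xi$ and $f$, so $\mathcal{L}_{\hat\xi}\omega=0$. For $Y=X+f\hat\xi$ we obtain
$$\mathcal{L}_Y\omega=-z\,df+\omega(\hat\xi)\,df=0,\qquad \omega(Y)=dF_{\Phi(v)}(\Phi(v))=1.$$
Thus $Y$ is the Reeb field of $\omega$, i.e., the geodesic field of $F$. The fields $X$ and $\hat\xi$ commute and annihilate $f$, so the geodesics are as stated. By homogeneity, the formula holds for $v$ of any length.

Secondly we find the Jacobi equation. Put $c(t)=\exp(tv)$, and identify vector fields along $\gamma$ with vector fields along $c$ by means of $d\psi_{tf(v)}$. Varying $v$ in $TM\backslash0$, we see that the Jacobi fields of $F$ are
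$$J=J_0+t\delta\,\xi,\qquad \delta=\langle\nu,J_0'\rangle,$$
where $J_0$ is any Jacobi field of $g$. The number $\delta$ is the variation of the first integral $f$, so it does not depend on $t$. As $\xi$ is a Jacobi field along $c$ and $\langle\nu,\xi'\rangle=0$, we get
$$J''+R(J,c')c'=2\delta\,\xi',\qquad \langle\nu,J'\rangle=\delta\,(1+\langle\nu,\xi\rangle).$$
So in a parallel frame along $c$, the Jacobi equation has
$$P_0=R(\cdot,c')c',\qquad P_1=-\frac{2\langle\nu,\cdot\rangle}{1+\langle\nu,\xi\rangle}\,\xi'.$$
Using $\langle\nu,\xi'\rangle=0$ once more, we see $\tr P_1=0$ and $P_1^2=0$. The corresponding frame along $\gamma$ is $g$-orthonormal, so Lemma \ref{lem-trace} ends the proof.
\end{proof}

\subsection{Proof of Theorem A}
Fix a Killing field $\xi\neq0$. By Theorem \ref{thm-nav}, each $F_f$ satisfies $\Ric=\lambda F_f^2$ and $S=0$. Here the volume form of $g$ is also the Busemann--Hausdorff volume form of $F_f$. Indeed, the unit ball of $F_f$ has volume $\int_{|v|\leq1}(1+\langle\nu,\xi\rangle)\,dv$, and $\int_{|v|\leq1}\nu\,dv$ is a parallel vector field, which vanishes because $\lambda>0$.

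The fundamental group is finite, so the holonomy group is compact. As it is not transitive, there is a nonconstant invariant smooth function on the unit sphere. Its powers span an infinite dimensional space of parallel functions. If $-v$ is not in the orbit of $v$, there is a nonzero odd invariant function, and its odd powers span an infinite dimensional space of odd parallel functions.

Let $\mathbf V$ be a $p$-dimensional subspace of one of these spaces, with $p>n^2+n$, $n=\dim M$. (Smaller $p$ are obtained by passing to subfamilies.) Choose $x_0$ with $\xi(x_0)\neq0$, and let $\iota(f)$ be the restriction of $F_f$ to the unit sphere of $T_{x_0}M$. The differential of $\iota$ at $0$ is $f\mapsto-f\langle\cdot,\xi(x_0)\rangle$, which is injective. So $\iota$ is bi-Lipschitz for the supremum norm on a small ball $\mathcal U\subset\mathbf V$.

If $F_f$ is isometric to $F_{f_0}$, then $\iota(f)$ is the restriction of $F_{f_0}\circ B$ for some linear isomorphism $B:T_{x_0}M\to T_xM$. These functions form a locally Lipschitz image of the frame bundle, which has dimension $n^2+n$. So each isometry class in $\mathcal U$ has Hausdorff dimension at most $n^2+n$. Likewise, the set of $f\in\mathcal U$ for which $\iota(f)$ is a Randers norm is closed and has dimension at most $n(n+3)/2<p$. Its complement is the required family.

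A simply connected symmetric space of compact type has an invariant Einstein metric and nonzero Killing fields. Its holonomy orbits meet a Cartan subspace in the orbits of the restricted Weyl group. They are not spheres when the rank is at least $2$, and the Weyl group does not contain $-1$ in the cases listed in (2). For a compact simple Lie group, take a bi-invariant $g$ and a left invariant $\xi$. The parallel functions are the bi-invariant ones, so $F_f$ is left invariant. This ends the proof of Theorem A.

\begin{example}
On $SU(3)$, take a left invariant $\xi\neq0$ and $f(v)=\varepsilon\sqrt{-1}\,\tr(v^3)/|v|^2$. Then $F_f^2=|y|^2-2f(y)\langle y,\xi\rangle+O(\varepsilon^2)$, and the second term is not a quadratic form. So for small $\varepsilon\neq0$, $F_f$ is a real analytic left invariant Einstein metric which is reversible and not Riemannian. Its geodesics through $e$ are the curves $\exp(tv)\exp(tf(v)\xi)$, so it is a geodesic orbit metric.
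\end{example}

\section{The Einstein equation for a foliation of Hopf type}

\subsection{A formula for the Ricci curvature}
Let $(M_1,g)$ be as in Section \ref{sec-Hopf}, and let $N$ be a symmetric space or a point. For a tangent vector $(y_1,y_2)$ of $M_1\times N$, the quantities $a$, $b$ and $Q$ refer to $y_1$. Consider a Finsler metric which, on an open cone where $a,b>0$, has the form
$$F^2=L(a,b,y_2),\qquad L_b>0,$$
with $L$ invariant under parallel transport of $y_2$. The indicatrix is then a graph $b=b(a,y_2)$. Put $\tau=L_a/L_b$. On the indicatrix, $\tau=-b'$, where the prime denotes the derivative in $a$ with $y_2$ fixed.

\begin{lemma}\label{lem-Ric}
On this part of the indicatrix, $S=0$ for the Riemannian volume form, and
$$\Ric=(\alpha+m\tau^2)a+(\alpha+m+2d-2d\tau)b-4ab\tau'+\Ric_N(y_2).$$
\end{lemma}

\begin{proof}
Take any real $t$, and a curve whose first component solves (\ref{eqgt}) and whose second component is a geodesic. By (\ref{eqda}) and $\langle Q,\yh\rangle=0$, both $a$ and $b$ are constant along it. So $L_a$ and $L_b$ are constant, and the $y_2$-gradient of $L$ is parallel. The Euler--Lagrange expression of $L$ along the curve is therefore $L_b$ times that of the Lagrangian $\tau a+b$ with $\tau$ frozen. The latter is $2g_\tau(\nabla_{\gamma'}\gamma'+2(\tau-1)Q,\cdot)$. This holds for $\tau>0$ by (\ref{eqgt}), and then for all $\tau$, since both expressions are affine in $\tau$. Choosing $t=\tau$, we see that the geodesics of $F$ solve the equation in Lemma \ref{lem-spray} with $W=(\tau-1)Q$.

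We have $\partial Q(w)=A_{w_{\mathcal H}}\yv+A_{\yh}w_{\mathcal V}$. So $\tr\partial Q=0$ and $\partial Q(Q)=A_Q\yv$. Also $\partial\tau(Q)=2\tau_b\langle\yh,Q\rangle=0$. Hence $\tr\partial W=0$, and Lemma \ref{lem-spray} applies.

The terms without derivatives of $\tau$ form a polynomial in $\tau$. For $\tau>0$ it equals $\Ric_{g_\tau}+\Ric_N$, so it is given by (\ref{eqRict}). By (\ref{eqQ}) and (\ref{eqda}), the remaining terms are
$$2\nabla_Q\tau-2(\tau-1)\,\partial\tau(A_Q\yv)=-4ab(\tau_a-\tau_b)+4(\tau-1)ab\,\tau_b=-4ab(\tau_a-\tau\tau_b).$$
On the indicatrix, $\tau_a-\tau\tau_b=\tau'$.
\end{proof}

\subsection{Proof of Theorem B}
Here $d=1$, $m=2k$ and $\alpha=0$. An invariant metric $F$ depends only on $\sigma=\langle y_1,\xi\rangle$, $b$ and $y_2$. It is invariant under parallel transport of $y_2$, because this transport is induced by $K$.

Let $\Omega\subset T_oN$ be the interior of the projection of the unit ball of $F$. Over $y_2\in\Omega$, the slice of the indicatrix is a smooth strongly convex hypersurface of revolution
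$$b=B(\sigma),\qquad \sigma_-\leq\sigma\leq\sigma_+ .$$
The function $B$ is positive and smooth inside the interval, and vanishes at its ends. Its derivative $B_\sigma$ is bounded, because the slice has positive curvature at its poles.

Where $b>0$ and $\sigma\neq0$, Lemma \ref{lem-Ric} applies with $a=\sigma^2$ and $\tau=-B_\sigma/2\sigma$. Since $4a\tau'=-B_{\sigma\sigma}-2\tau$, the equation $\Ric=\lambda F^2$ becomes
\begin{equation}\label{eqcircle}
BB_{\sigma\sigma}+\tfrac m4B_\sigma^2+(m+2)B=\lambda_1,\qquad\text{where }\lambda_1=\lambda-m|y_2|^2 .
\end{equation}
By continuity, this holds at $\sigma=0$ too. It has the first integral
\begin{equation}\label{eqint}
B^{m/2}\big(B_\sigma^2+4B-4\lambda_1/m\big).
\end{equation}
Letting $\sigma\to\sigma_+$, we see that (\ref{eqint}) vanishes. Then (\ref{eqcircle}) gives $B_{\sigma\sigma}=-2$, and $B=\lambda_1/m-(\sigma-w)^2$ with $w=\frac12(\sigma_++\sigma_-)$.

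Taking $y_2=0$ shows $\lambda>0$, so we can rescale $F$ to have $\lambda=m$. The slice over $y_2$ is then the round sphere with center $w(y_2)\xi$ and radius $(1-|y_2|^2)^{1/2}$. By strict convexity, the slices shrink to points as $y_2$ tends to $\partial\Omega$. So $\overline\Omega=\mathbb B$, and the indicatrix is (\ref{eqB}).

The function $w$ is $H$-invariant and smooth on $\Omega$. Consider the part of the indicatrix in $\mathbb{R}\xi\oplus T_oN$. By strong convexity, its projection to $T_oN$ is a fold over $\partial\mathbb B$. The function $w$ is the mean of $\sigma$ over the two sheets. So it is smooth up to the boundary, by Whitney's theorem on even functions \cite{Wh}.

Conversely, if the indicatrix is (\ref{eqB}), then $B=1-|y_2|^2-(\sigma-w)^2$ solves (\ref{eqcircle}) with $\lambda=m$. So $\Ric=mF^2$ on a dense set, hence everywhere. Finally, it is an open condition on $w$ that (\ref{eqB}) be strongly convex and enclose the origin, and $w=0$ satisfies it. This ends the proof of Theorem B.

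\begin{remark}\label{rem-circle}
When $N$ is a point, (\ref{eqcircle}) has a two-parameter family of solutions for each $\lambda$. The proof shows that those which give Finsler metrics have (\ref{eqint}) equal to zero, and are Randers metrics. The computation is the same on any Sasaki--Einstein manifold.
\end{remark}

\section{Reversible Einstein metrics on spheres and projective spaces}

In this section $N$ is a point, $m=4q$, and $(d,\alpha)$ is $(3,2)$ or $(2,4)$. Put
$$\mu=m+2d,\qquad \tau_*=\alpha/\mu .$$
We assume that $\mu$ is large. The letters $c$ and $C$ denote positive constants independent of $\mu$.

\subsection{A singular boundary value problem}
By Lemma \ref{lem-Ric}, the Einstein equation for the indicatrix $b=b(a)$ is
\begin{equation}\label{eqE}
b'=-\tau,\qquad 4ab\tau'=(\alpha+m\tau^2)a+(\alpha+\mu-2d\tau)b-\lambda .
\end{equation}
We call a solution {\it admissible} if it is smooth on a closed interval $[0,a_1]$, with $b>0$ on $[0,a_1)$ and $b(a_1)=0$, and if it satisfies
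\begin{equation}\label{eqconv}
\tau>0,\qquad \tau(b+\tau a)+2ab\tau'>0 .
\end{equation}

For an admissible solution, the equation $|\yh|^2-b(|\yv|^2)=0$ defines a smooth closed centrally symmetric hypersurface in each tangent space. Half the Hessian of the defining function is
$$|w_{\mathcal H}|^2+\tau|w_{\mathcal V}|^2+2\tau'\langle\yv,w_{\mathcal V}\rangle^2 .$$
It is positive on vectors orthogonal to both $\yv$ and $\yh$. When $ab>0$ there is one more tangent direction, $w=b\yv-\tau a\yh$. It is orthogonal to the previous ones for this form, and gives the value $ab\,(\tau(b+\tau a)+2ab\tau')>0$. So the hypersurface is strongly convex.

Thus an admissible solution defines a reversible Finsler metric with $\Ric=\lambda F^2$ and $S=0$. It is invariant under all isometries of $g$ which preserve the foliation. It is Riemannian only if $\tau$ is constant. Its Busemann--Hausdorff volume form is a constant multiple of that of $g$.

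\begin{lemma}\label{lem-ends}
\begin{enumerate}
\item For $0<\tau_0<1$ and $\lambda=\alpha+\mu-2d\tau_0$, there is a unique solution of (\ref{eqE}) which is smooth at $a=0$, with $b(0)=1$ and $\tau(0)=\tau_0$. It depends continuously on $\tau_0$.
\item Suppose that a solution has $b>0$ for $a<a_1$, where $a_1>0$, and that $b\to0$ and $\tau\to\tau_1>0$ as $a\to a_1$. Then it extends smoothly to $a_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The solutions are orbits of the vector field
$$4ab\,\partial_a-4ab\tau\,\partial_b+\big((\alpha+m\tau^2)a+(\alpha+\mu-2d\tau)b-\lambda\big)\partial_\tau .$$
It has a curve of zeros in the plane $a=0$, with eigenvalues $0$, $4b$, $-2db$. It has another in the plane $b=0$, with eigenvalues $0$, $-4a\tau$, $2ma\tau$. Both curves are normally hyperbolic at the points in question. By the stable manifold theorem \cite{HPS}, each such zero has a smooth stable curve and a smooth unstable curve. They depend continuously on parameters, and contain all orbits converging to that zero in forward and backward time respectively.

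The unstable curve of $(0,1,\tau_0)$ is transversal to $a=0$, which proves (1). In (2), the time $\int da/(4ab)$ diverges because $b\leq C'(a_1-a)$ for some $C'$. So $(a_1,0,\tau_1)$ is a zero, and the orbit lies on its stable curve. The tangent vector of that curve has nonzero $a$- and $b$-components, which proves (2).
\end{proof}

For a given $\lambda$, the solutions of (\ref{eqE}) depend on two parameters, and smoothness at either end leaves only one. We have to achieve smoothness at both ends, together with (\ref{eqconv}).

Differentiating (\ref{eqE}) gives
\begin{equation}\label{eqE2}
4ab\tau''+\big((2d+4)b-(2m+4)\tau a\big)\tau'=\mu(\tau-\tau_*)(\tau-1).
\end{equation}
The constant solutions $\tau=1$ and $\tau=\tau_*$ are the two Riemannian Einstein metrics. Introduce
$$T=1+u=\tau/\tau_*,\qquad x=\tau_*a/b,\qquad s=\tfrac\mu2\log a,$$
and denote $d/ds$ by a dot. Then (\ref{eqE2}) and $b'=-\tau$ become
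\begin{equation}\label{equ}
\ddot u-D\dot u+Eu=0,\qquad \dot x=\tfrac2\mu\,x(1+Tx),
\end{equation}
where
$$D=\frac{(m+2)Tx-d}{\mu},\qquad E=\frac{x(1-\tau)}{\alpha}.$$
For $ab>0$, the condition (\ref{eqconv}) becomes
\begin{equation}\label{eqconv2}
T>0,\qquad T(1+Tx)+\mu\dot u>0 .
\end{equation}

For small $u$, (\ref{equ}) is close to $\ddot u-x\dot u+xu/\alpha=0$ with slowly increasing $x$. This equation oscillates with frequency $\kappa$ until $x$ reaches the turning point $x_+$, where
$$x_+=4/\alpha,\qquad \kappa(x)=\sqrt{x/\alpha-x^2/4}.$$
We put
$$\varepsilon=(\log\mu)^{-3},\qquad I=[x_+-2\varepsilon,\ x_+-\varepsilon],\qquad \Psi(\zeta)=\int_0^\zeta\frac{\kappa(x)\,dx}{2x(1+x)} .$$

\subsection{Small oscillations}
For $\zeta\in I$, let $u_\zeta$ be the solution from Lemma \ref{lem-ends}(1) whose value at $a=0$ is
$$\delta=\mu^{-K}(1+\zeta)^{-\mu/4}.$$
The constant $K\geq6$ is fixed in the next lemma.

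\begin{lemma}\label{lem-small}
There are constants $K$ and $C$ such that, for large $\mu$ and all $\zeta\in I$, the following hold for $u=u_\zeta$.
\begin{enumerate}
\item The solution exists up to $x=\zeta$, and $|u|+|\dot u|\leq\mu^{-4}$ there. In particular (\ref{eqconv2}) holds for $x\leq\zeta$.
\item Write $\kappa u=\rho\sin\varphi$ and $\dot u-\frac12Du=\rho\cos\varphi$, where $\rho>0$ and $\varphi$ is continuous, with $\varphi\in(0,\pi)$ before the first zero of $u$. At $x=\zeta$ we have
$$\rho\geq\mu^{-K-C},\qquad |\varphi-\mu\Psi(\zeta)|\leq C\log\mu .$$
\item The $i$-th zero of $u$ is the point where $\varphi=i\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on the maximal initial interval on which $x\leq\zeta$ and $|u|+|\dot u|\leq\mu^{-4}$, and improve the second bound. The constants below do not depend on $K$. On this interval $x$ is increasing, and
\begin{equation}\label{eqds}
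ds=\big(1+O(\mu^{-4})\big)\frac{\mu\,dx}{2x(1+x)} .
\end{equation}
As $\dot u\to0$ for $s\to-\infty$, and $D<0$ for small $x$, we have
\begin{equation}\label{eqdot}
\dot u(s)=-\int_{-\infty}^s\exp\Big(\int_{s'}^sD\Big)\,Eu\,ds' .
\end{equation}

Firstly consider $x\leq x_0=c_0\mu^{-2}$. Here $D\leq0$ and $0<E\leq x/\alpha$. By (\ref{eqds}) and (\ref{eqdot}),
$$|\dot u|\leq C\mu x\sup|u|,\qquad |u-\delta|\leq C\mu^2x\sup|u| .$$
Fix $c_0$ so small that this forces $\delta/2\leq u\leq3\delta/2$. At $x=x_0$ we then have $\varphi\in(0,\pi)$ and $\log\rho=\log\delta+O(\log\mu)$.

Secondly consider $x_0\leq x\leq\zeta$. Put $V=E-\frac14D^2+\frac12\dot D$. Then (\ref{equ}) gives
\begin{align*}
\dot\varphi&=\kappa+\frac{V-\kappa^2}{\kappa}\sin^2\varphi+\frac{\dot\kappa}{\kappa}\sin\varphi\cos\varphi,\\
\frac{\dot\rho}{\rho}&=\frac D2-\frac{V-\kappa^2}{\kappa}\sin\varphi\cos\varphi+\frac{\dot\kappa}{\kappa}\sin^2\varphi .
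\end{align*}
At a zero of $u$ we have $\dot\varphi=\kappa>0$, which proves (3). Moreover,
$$D=x+O(\mu^{-1}),\qquad \dot D=O(x/\mu),\qquad E=x/\alpha+O(x/\mu),$$
so $V-\kappa^2=O(x/\mu+\mu^{-2})$. Since $\kappa=\frac12\sqrt{x(x_+-x)}$, we get
$$\int\frac{|V-\kappa^2|}{\kappa}\,ds\leq C\int_{x_0}^{x_+}\Big(1+\frac1{\mu x}\Big)\frac{dx}{\kappa}\leq C .$$
The function $\kappa$ has one maximum, and $\kappa\geq c/\mu$ on $[x_0,\zeta]$. So $\int|\dot\kappa/\kappa|\,ds\leq C\log\mu$. Integrating the leading terms with (\ref{eqds}), we obtain
$$\varphi=\mu\Psi(x)+O(\log\mu),\qquad \log\rho=\log\delta+\tfrac\mu4\log(1+x)+O(\log\mu).$$

By the choice of $\delta$, $\rho\leq\mu^{-K+C}$ for $x_0\leq x\leq\zeta$. Since $|u|+|\dot u|\leq C\mu\rho$, a large fixed $K$ gives $|u|+|\dot u|\leq\frac12\mu^{-4}$. So the interval extends to $x=\zeta$. This proves (1), and the last display proves (2).
\end{proof}

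\subsection{Escape near the turning point}

\begin{lemma}\label{lem-escape}
Fix $K'>0$, and let $\mu$ be large. Suppose that a solution of (\ref{equ}) has $x\in I$, $u=0$ and $\dot u\geq\mu^{-K'}$ at $s=s_1$. Then for $s>s_1$, $\dot u$ does not vanish before $\tau$ reaches $1$.
\end{lemma}

\begin{proof}
Assume conversely that it does. Then $r=\dot u/u$ passes from $+\infty$ to $0$. Let $s_2>s_1$ be the first time at which $r=r_0$, where $r_0=x_+/2=2/\alpha$. On $(s_1,s_2]$ we have $u>0$, $r\geq r_0$ and $x\geq2r_0-2\varepsilon$. We also have $D\geq(1-C/\mu)Tx$ and $E\leq xr_0/2$. Hence
$$Dr-E\geq x\big((1-C/\mu)Tr-\tfrac12r_0\big)>0 .$$
Inserting the lower bound for $x$, and $T=1+u$, we get
\begin{equation}\label{eqRiccati}
\dot r=-r^2+Dr-E\geq-(r-r_0)^2-C\varepsilon r+r_0ur .
\end{equation}

So $\eta=r-r_0$ satisfies $\dot\eta\geq-2\eta^2-C\varepsilon$. To pass from $+\infty$ to $0$, it needs a time
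$$s_2-s_1\geq c\,\varepsilon^{-1/2}=c(\log\mu)^{3/2}.$$
On $(s_1,s_2]$ we have $\ddot u=u(Dr-E)>0$, so $u(s_1+1)\geq\mu^{-K'}$. Since $\dot u\geq r_0u$, it follows that
$$u(s_2)\geq\mu^{-K'}\exp\big(r_0(c(\log\mu)^{3/2}-1)\big)\geq1 .$$
Now (\ref{eqRiccati}) gives $\dot r(s_2)\geq r_0^2-C\varepsilon r_0>0$. But $r$ reaches $r_0$ from above at $s_2$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem C}
We argue in four steps.

{\bf Step 1}. Let $\varphi(\zeta)$ be the value of $\varphi$ for $u_\zeta$ at $x=\zeta$. It is a continuous function on $I$. Since $\kappa\geq c\sqrt\varepsilon$ on $I$, Lemma \ref{lem-small} gives
$$\varphi(x_+-\varepsilon)-\varphi(x_+-2\varepsilon)\geq c\mu\varepsilon^{3/2}-C\log\mu\geq\tfrac12c\mu(\log\mu)^{-9/2}.$$
So for large $q$ there are at least $q/(\log q)^5$ positive integers $j$ with
$$\varphi(x_+-2\varepsilon)<2j\pi<(2j+1)\pi<\varphi(x_+-\varepsilon).$$
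Fix such a $j$. Choose $\zeta'<\zeta''$ in $I$ with $\varphi(\zeta')=2j\pi$, $\varphi(\zeta'')=(2j+1)\pi$, and $\varphi\geq2j\pi$ between them. For $\zeta\in[\zeta',\zeta'']$, the $2j$-th zero of $u_\zeta$ occurs at some $x\leq\zeta$. There $\dot u>0$, so this zero depends continuously on $\zeta$.

{\bf Step 2}. Follow $u_\zeta$ beyond its $2j$-th zero, as long as $b>0$. Let $\mathcal U_1$ be the set of $\zeta\in[\zeta',\zeta'']$ for which $\dot u$ vanishes before $\tau$ reaches $1$. Let $\mathcal U_2$ be the set for which $\tau$ reaches $1$ before $\dot u$ vanishes. The two events cannot happen at the same point, by uniqueness for (\ref{eqE2}) and because $\tau\equiv1$ solves it.

These sets are disjoint. The set $\mathcal U_1$ is open because $\ddot u=-Eu<0$ at the zero of $\dot u$. The set $\mathcal U_2$ is open because $\tau$ crosses $1$ transversally.

For $\zeta=\zeta''$, the next zero of $u$ occurs at $x=\zeta''$, while $u$ is still small. So $\zeta''\in\mathcal U_1$ by Rolle's theorem. For $\zeta=\zeta'$, the $2j$-th zero occurs at $x=\zeta'\in I$, where $\dot u=\rho\geq\mu^{-K-C}$. So $\zeta'\notin\mathcal U_1$ by Lemma \ref{lem-escape}. By connectedness, some $\zeta\in[\zeta',\zeta'']$ belongs to neither set.

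{\bf Step 3}. For this $\zeta$, after the $2j$-th zero of $u$ we have $\tau'>0$ and $\tau_*<\tau<1$ as long as $b>0$. Since $b'=-\tau$, the solution continues until $b$ reaches $0$ at a finite $a_1$, and $\tau$ has a positive limit there. By Lemma \ref{lem-ends}, the solution is smooth on $[0,a_1]$.

The condition (\ref{eqconv}) holds up to the $2j$-th zero by Lemma \ref{lem-small}(1). It holds afterwards because $\tau'>0$, and at both ends because $\tau>0$. So the solution is admissible. It defines a reversible Einstein metric $F_j$ with $S=0$ and $\lambda=\alpha+\mu-2d\tau(0)>0$. As $\tau$ is not constant, $F_j$ is not Riemannian. On $S^{4q+3}$ and $\mathbb{C}P^{2q+1}$ it is $Sp(q+1)$-invariant.

{\bf Step 4}. It remains to distinguish the metrics $F_j$. On $(0,a_1)$ we have $E>0$, and $\ddot u=-Eu$ at each critical point of $u$. So $u$ has exactly one critical point between consecutive zeros. It has none before the first zero by (\ref{eqdot}), and none after the last. Hence $\tau$ has exactly $2j-1$ critical points in $(0,a_1)$.

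The linear isometry group of a tangent norm of $F_j$ is compact and contains $SO(d)\times SO(m)$. The subalgebra $so(d)\oplus so(m)$ is maximal in $so(d+m)$, and the norm is not Euclidean. So $SO(d)\times SO(m)$ is the identity component of this group. The differential of a homothety from $F_j$ to $F_{j'}$ conjugates these identity components. It therefore preserves the vertical and horizontal subspaces, and is a similarity on each. Thus the two curves $b=b(a)$ differ by rescalings of $a$ and $b$. This preserves the number of critical points of $\tau$, so $j=j'$.

This ends the proof of Theorem C.

\end{document}
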